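# Ending lamination spaces of genus at most three are Nöbeling spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S$ have genus $g$ and $p$ punctures, and let $n=3g+p-4\ge1$. We prove that the ending lamination space of $S$ has dimension between $n$ and $n+\max(0,g-3)$. This settles, for every $S$, whether its dimension equals $\operatorname{vcd}\mathrm{Mod}(S)-1$: it does only when $g\le1$ or $(g,p)=(2,0)$. We also prove the Hensel–Przytycki conjecture for all surfaces of genus at most three, and show that the $n$-th homotopy group of ending lamination space never vanishes. The main tool is to double the arc complex of a bordered surface.

## 1. Introduction

Let $S=S_{g,p}$ be an orientable surface with $n=3g+p-4\ge1$. Its ending lamination space $\mathcal{EL}$ is the Gromov boundary of its curve complex $C$ [MM, Kl]. The Nöbeling space $\nu_n$ is the set of points of $\mathbb R^{2n+1}$ with at most $n$ rational coordinates.

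There have been two competing predictions about $\mathcal{EL}$.

1. Following a 2005 question of Bestvina and Bromberg, Hensel and Przytycki conjectured that $\mathcal{EL}\cong\nu_n$ [HP, Conjecture 1.1].
2. The dimension of $\mathcal{EL}$ was expected to be $\operatorname{vcd}-1$ [Ham, after Proposition 7]; compare Gabai's duality conjectures [Ga, §19]. Here $\operatorname{vcd}$ is the virtual cohomological dimension of $\mathrm{Mod}(S)$. It equals $p-3$ if $g=0$, $4g-5$ if $p=0$, and $4g+p-4$ otherwise [Har].

**Previous results.** Hensel and Przytycki proved their conjecture for $S_{0,5}$ and $S_{1,2}$. Gabai [Ga] proved it for all punctured spheres, hence also for $S_{2,0}$, whose curve complex is that of $S_{0,6}$. For every $S$, he proved that $\mathcal{EL}$ is $(n-1)$-connected and locally $(n-1)$-connected, and that $\dim\mathcal{EL}\le\operatorname{vcd}$. Bestvina and Bromberg [BB] obtained the same bound for capacity dimension. The best previous upper bound is Hamenstädt's $\dim\mathcal{EL}\le\operatorname{vcd}-1$ [Ham].

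**New results.**

**Theorem A.** *For every $S$,*
$$n\le\dim\mathcal{EL}\le n+\max(0,g-3).$$
*In particular, $\dim\mathcal{EL}=\operatorname{vcd}-1$ if and only if $g\le1$ or $(g,p)=(2,0)$.*

**Theorem B.** *$\mathcal{EL}\cong\nu_n$ if and only if $\dim\mathcal{EL}=n$. Hence the Hensel–Przytycki conjecture holds for $g\le3$ and every $p$.*

**Theorem C.** *For every $S$, $\pi_n(\mathcal{EL})\neq0$. Thus Gabai's connectivity theorem is sharp, and the homotopy type of $\mathcal{EL}$ determines $3g+p$.*

For $g\ge4$ we do not decide the Hensel–Przytycki conjecture. We reduce it to a question of dimension and lower the upper bound to $4g+p-7$.

**Method.** We work with variants of Penner's arc complexes of bordered surfaces [Pe], and use two ideas.

The first is that adding a piece of boundary data suspends an arc complex, as also happens in [Pe]. We prove an analogue for planar surfaces and then double them. The doubled arc complexes carry all the homology of the curve complex of a closed surface, yet they have bounded diameter in it. So this homology is invisible from the Gromov boundary, and the dimension drops.

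The second, which resembles an argument credited in [Pe] to Sullivan, is to obtain an obstruction from a fixed-point-free action and the cup product of a projective space. Applied to the reflection of a doubled surface, it gives Theorem C.

## 2. Background

Write $P=\mathcal{PML}(S)\cong S^{2n+1}$. Let $\mathcal F\subset P$ be the dense set of filling laminations, and let $\phi:\mathcal F\to\mathcal{EL}$ forget the measure. Let $T$ be Teichmüller space. Put
$$D=n+1+\max(0,g-3).$$

Fix a torsion-free finite-index subgroup $\Gamma\le\mathrm{PMod}(S)$. If $g\ge2$, take it to be the preimage of such a subgroup $\Gamma_0\le\mathrm{Mod}(S_g)$. Let $\operatorname{sys}:T\to C^{(0)}$ be a $\Gamma$-equivariant choice of shortest curve. Fix a vertex $o\in C$.

We use the following results.

**(MM)** [MM] The complex $C$ is hyperbolic and $\operatorname{sys}$ is coarsely Lipschitz. The image of a Teichmüller segment lies uniformly close to a geodesic joining the images of its endpoints.

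**(K)** [Kl] Identify $T\setminus\{x_0\}$ with $P\times(0,\infty)$ by Teichmüller rays from $x_0$, with $\mu$ becoming short along the ray $(\mu,t)$. If $t_i\to\infty$, then $\operatorname{sys}(\mu_i,t_i)\to\lambda\in\mathcal{EL}$ if and only if every accumulation point of $(\mu_i)$ lies in $\phi^{-1}(\lambda)$.

**(G)** [Ga] The space $\mathcal{EL}$ is Polish, finite-dimensional, $(n-1)$-connected and locally $(n-1)$-connected. The map $\phi$ is closed, and its fibres are compact convex cells in train track coordinates.

**(Har)** [Har, Iv] Torsion-free finite-index subgroups of $\mathrm{Mod}(S_g)$, $g\ge2$, are duality groups of dimension $4g-5$ with dualizing module $\mathrm{St}_g=\widetilde H_{2g-2}(C(S_g))$. Those of $\mathrm{PMod}(S_{0,r})$ are duality groups of dimension $r-3$ with dualizing module $\widetilde H_{r-4}(C(S_{0,r}))$. Here $C(S_{0,4})$ is discrete. The group $\Gamma$ has a finite classifying space. The thin part of $T$ is homotopy equivalent to $C$, which is simply connected when $n\ge2$.

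We also use an immediate consequence of thin triangles.

**(H)** Suppose $y_i$ lies within a fixed distance of a geodesic $[a_i,b_i]$ in $C$. If $a_i,b_i\to\lambda\in\mathcal{EL}$, then $y_i\to\lambda$. If $y_i\to\lambda$, then a subsequence of $(a_i)$ or of $(b_i)$ tends to $\lambda$.

**Two flows on $T$.** Choose $\varepsilon$ so that closed geodesics of length at most $4\varepsilon$ are disjoint. For any smooth function $u$ there is a $\Gamma$-invariant vector field on $T$ along which
$$\dot\ell_\alpha=u(\ell_\alpha)\qquad\text{whenever }\ell_\alpha\le3\varepsilon .$$
Such fields exist locally in Fenchel–Nielsen coordinates, and partitions of unity preserve the condition.

The *thickening flow* has $u(\ell)=2\varepsilon-\ell$. The *pinching flow* has $u(\ell)=-\ell$. By Mumford compactness, the first exists for all positive times and the second for all times. In forward time, both preserve each condition $\ell_\alpha\le3\varepsilon$.

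## 3. Reflections

We prove Theorem C and the lower bound in Theorem A.

Realize $S$ as the double of a planar surface with $g+1$ boundary components, with the punctures on the boundary. Let $\rho$ be the reflection, and choose a $\rho$-invariant complete hyperbolic metric of finite area.

**Lemma 1.** *The involution $\rho$ acts freely on $\mathcal{EL}$.*

*Proof.* Suppose $\rho\lambda=\lambda$. A component $m$ of the mirror is a closed or cusp-to-cusp geodesic, so $\lambda$ crosses it. A leaf through a point of $m$ meets its mirror image, hence equals it, and is therefore perpendicular to $m$. By minimality the leaf returns to $m$, again perpendicularly. The intervening segment and its mirror image form a closed leaf, a contradiction. ∎

The Hubbard–Masur theorem [HM] identifies $P$ equivariantly with the set of rays in the space $Q\cong\mathbb C^{n+1}$ of integrable holomorphic quadratic differentials. The action of $\rho$ on $Q$ is conjugate-linear, so its eigenspaces $Q^\pm$ both have real dimension $n+1$.

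By Lemma 1, $\mathcal F$ misses the sphere of $Q^+$. Projection to $Q^-$ therefore gives an equivariant map $\mathcal F\to S^n$, where $S^n$ has the antipodal action.

Let $w\in\check H^1(\mathcal{EL}/\rho;\mathbb Z/2)$ be the class of the double cover. The map $\mathcal F/\rho\to\mathcal{EL}/\rho$ is a closed surjection whose fibres are compact cells. By the Vietoris–Begle theorem it is an isomorphism on Čech cohomology. The pullback of $w$ comes from $\mathbb{RP}^n$, so $w^{n+1}=0$.

If $\mathcal{EL}$ is $(k-1)$-connected, there is an equivariant map $S^k\to\mathcal{EL}$. Pulling back to $\mathbb{RP}^k$ then shows $w^k\ne0$. Hence $\mathcal{EL}$ is not $n$-connected, and (G) gives Theorem C. Taking $k=n$ gives $\dim\mathcal{EL}=\dim(\mathcal{EL}/\rho)\ge n$. ∎

## 4. Doubled arc complexes span the Steinberg module

Let $g\ge3$. Let $F$ be a sphere with boundary components $\partial_0,\dots,\partial_g$, so that its double is $S_g$. Boundary twists of $F$ double to the identity. Doubling therefore embeds $K=\mathrm{PMod}(S_{0,g+1})$ in $\mathrm{Mod}(S_g)$, and the image fixes each oriented curve $\partial_i$.

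For $I\subset\{0,\dots,g\}$, let $\mathcal A_I$ be the complex whose vertices are the isotopy classes of:

- essential non-peripheral curves in $F$;
- boundary components $\partial_i$ with $i\in I$;
- essential arcs with both endpoints on $\bigcup_{i\in I}\partial_i$.

Endpoints may slide along the boundary. Simplices are disjoint families, so $\partial_i$ is not adjacent to an arc ending on it. Put $\mathcal A=\mathcal A_{\{0,\dots,g\}}$.

Send each vertex to the barycentre of its doubled multicurve and extend linearly. This gives a $K$-equivariant *doubling map* $\mathcal A\to C(S_g)$.

**Lemma 2.** *As $K$-modules, $\widetilde H_{2g-2}(\mathcal A)\cong\widetilde H_{g-3}(C(S_{0,g+1}))$.*

*Proof.* Let $j\notin I$. The complex $\mathcal A_{I\cup\{j\}}$ is the union of the star of $\partial_j$ and the subcomplex $\mathcal A'$ obtained by deleting that vertex. Their intersection is $\mathcal A_I$.

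We contract $\mathcal A'$ by Hatcher's surgery flow [Hat]. Fix an essential arc $b$ with both ends on $\partial_j$. Cut the strands crossing $b$, in order, and redirect their ends along $b$ to its initial point, discarding inessential arcs.

A non-peripheral curve becomes an essential arc. An essential arc becomes two arcs, at least one of which is essential. All new endpoints lie on $\partial_j$, so disjointness from the vertices $\partial_i$, $i\in I$, is preserved. The flow therefore retracts $\mathcal A'$ onto the star of $b$.

Mayer–Vietoris now gives $K$-equivariant suspension isomorphisms $\widetilde H_{k+1}(\mathcal A_{I\cup\{j\}})\cong\widetilde H_k(\mathcal A_I)$. Apply them $g+1$ times, starting from $\mathcal A_\emptyset=C(S_{0,g+1})$. ∎

**Lemma 3.** *The $\mathrm{Mod}(S_g)$-translates of the image of $\widetilde H_{2g-2}(\mathcal A)$ span $\mathrm{St}_g$.*

*Proof.* Broaddus [Br, §4] proved that the orbit of one class $\sigma$ spans $\mathrm{St}_g$. It comes from $2g$ loops at a marked point, each crossing only its neighbours in the sequence. Forgetting the marked point makes them a chain of curves $c_1,\dots,c_{2g}$.

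For nonempty proper $J\subset\{1,\dots,2g\}$, let $Y_J$ be a regular neighbourhood of the corresponding loops. The class $\sigma$ is represented by the map from the barycentric subdivision of the boundary of a $(2g-1)$-simplex that sends $J$ to the essential boundary of $Y_J$.

Let $C_J\subset C(S_g)$ be spanned by the curves isotopic into $Y_J$. It is a cone on any essential boundary curve of $Y_J$, and it increases with $J$. Consequently, *any* map sending each simplex $J_0\subset\dots\subset J_k$ into $C_{J_k}$ represents $\sigma$. We construct one that factors through $\mathcal A$.

After a change of coordinates, $c_{2i+1}=\partial_i$, and $c_{2i}$ is the double of an arc from $\partial_{i-1}$ to $\partial_i$. Choose regular neighbourhoods $N_J\subset F$ of $\bigcup_{j\in J}(c_j\cap F)$, strictly nested as $J$ increases. Each maximal block of consecutive indices in $J$ contributes one of the following to the frontier of $N_J$:

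- a curve surrounding a nonempty set of the components $\partial_0,\dots,\partial_{g-1}$;
- two arcs joining distinct boundary components;
- an arc from one boundary component to itself, separating the others into two nonempty sets.

In the last case, one set could be empty only for the excluded block $\{1,\dots,2g\}$.

Reading a boundary-parallel curve as the vertex $\partial_i$, each frontier is a simplex of $\mathcal A$. The frontiers of nested neighbourhoods span a simplex together. Send $J$ to the barycentre of its frontier and extend linearly. The double of this map sends $J_0\subset\dots\subset J_k$ into $C_{J_k}$, as required. ∎

## 5. A vanishing theorem

Call a subgroup of a pure mapping class group *parabolic* if it has type $FP_\infty$ and fixes an oriented essential curve.

**Proposition 4.** *Let $M$ be a $\Gamma$-module such that $H^j(H;M)=0$ for every $j>0$ and every parabolic $H\le\Gamma$. Then $H^j(\Gamma;M)=0$ for $j>D$.*

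*Proof.* If $g\le1$, then $D=\operatorname{cd}\Gamma$. So assume $g\ge2$.

**Step 1: punctures.** Let $\Gamma_q\le\mathrm{PMod}(S_{g,q})$ be the preimage of $\Gamma_0$, so that $\Gamma_p=\Gamma$. For parabolic $H\le\Gamma_q$, let $\widetilde H$ be its preimage in $\Gamma$. We claim that
$$H^j(\widetilde H;M)=0\qquad\text{for }j>p-q.\tag{1}$$

We use downward induction on $q$. The case $q=p$ is the hypothesis.

Suppose $H$ fixes the oriented curve $\alpha$. Its preimage $H'\le\Gamma_{q+1}$ is an extension of $H$ by $\pi_1(S_{g,q})$. It acts without inversions on the Bass–Serre tree of $\alpha$, with the same finite quotient graph as $\pi_1(S_{g,q})$.

By [KLS], this tree is equivariantly the subcomplex of $C(S_{g,q+1})$ spanned by the curves that become $\alpha$ when the last puncture is forgotten. Each vertex or edge stabilizer therefore fixes an oriented curve. It is also an extension of $H$ by a finitely generated free group, so it is parabolic.

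The Mayer–Vietoris sequence for the action of $\widetilde H$ on the tree now proves (1).

Let $B=\ker(\Gamma\to\Gamma_0)$. Taking $q=0$ and $H=1$ in (1) gives $H^j(B;M)=0$ for $j>p$. Put $E=H^p(B;M)$. By the Hochschild–Serre spectral sequence, $H^j(\Gamma;M)=0$ for $j>4g-5+p$, and
$$H^{4g-5+p}(\Gamma;M)=H^{4g-5}(\Gamma_0;E)=H_0(\Gamma_0;\mathrm{St}_g\otimes E).\tag{2}$$
This finishes the case $g=2$. For $g\ge3$ we have $D=4g-6+p$, so it remains to show that (2) vanishes.

**Step 2: doubled arc complexes.** For $f\in\mathrm{Mod}(S_g)$, put $K_f=\Gamma_0\cap fKf^{-1}$. This is a parabolic duality group of dimension $g-2>0$. By Lemma 2, its dualizing module $A_f$ is $\widetilde H_{2g-2}(\mathcal A)$, with the action transported by $f$.

Duality, the Hochschild–Serre spectral sequence and (1) give
$$H_0(K_f;A_f\otimes E)=H^{g-2}(K_f;E)=H^{g-2+p}(\widetilde K_f;M)=0 .$$
By Lemma 3, the images of these groups span the group (2). Hence it is zero. ∎

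## 6. Proof of Theorem A

The passage from group cohomology to the dimension of a boundary follows the philosophy of Bestvina and Mess [BM]. Since $C$ is not locally finite, we give a direct argument.

Let $\Delta_*$ be the integral chain complex generated by all ordered tuples of vertices of $C$. For a set $Y$ of vertices, let $\operatorname{hull}_R(Y)$ be the set of vertices within distance $R$ of a geodesic joining two points of $Y$.

**Lemma 5.** *There are $R>0$ and an augmentation-preserving chain map $\theta:\Delta_*\to\Delta_*$ that vanishes in degrees above $D$, such that $\theta(\tau)$ is supported in $\operatorname{hull}_R(\tau)$ for every tuple $\tau$.*

*Proof.* Let $X$ be a contractible simplicial complex with a free cocompact $\Gamma$-action, and let $X_*$ be its chain complex. Assign a vertex $\operatorname{sys}(e)\in C$ equivariantly to each simplex $e$ of $X$. Ordering the vertices of $X$ and applying $\operatorname{sys}$ to them gives a chain map $\beta:X_*\to\Delta_*$.

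*A chain map in the other direction.* Compose the time-$\log2$ map of the thickening flow with an equivariant map $T\to X$. The composite changes $\operatorname{sys}$ by a bounded amount. Indeed, the flow keeps short curves short, and points with no short curve lie in a cocompact set. Moreover, the time-$\log2$ map lands in the cocompact set where all lengths are at least $\varepsilon$.

For each vertex $v$ of $C$, choose $x_v\in T$ with $\operatorname{sys}(x_v)=v$. Fill each tuple of these points by iterated coning along Teichmüller geodesics. Map the resulting singular simplices to $X$, and pass to simplicial chains by a chain equivalence respecting subcomplexes.

This gives a chain map $\alpha:\Delta_*\to X_*$. By (MM), in each fixed degree the simplices of $\alpha(\tau)$ have systoles uniformly close to $\operatorname{hull}_0(\tau)$.

*A bounded splitting.* Put $W=X_{D+1}/\partial X_{D+2}$. Let $W(v,r)\subset W$ be generated by the simplices $e$ with $d(\operatorname{sys}(e),v)\le r$. Define
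$$M=\{m:\Gamma\to W\ :\ \text{there is }r\text{ with }m(x)\in W(xo,r)\text{ for all }x\},$$
with the action $(\gamma m)(x)=m(x\gamma)$.

Let $H$ be a parabolic subgroup fixing a curve $v$. Then $M$ is the increasing union of the $H$-submodules
$$M_r=\{m:m(x)\in W(xv,r)\text{ for all }x\}=\prod_{xH}\operatorname{Map}\bigl(xH,W(xv,r)\bigr).$$
Each $M_r$ is coinduced from the trivial subgroup. Since $H$ has type $FP_\infty$, its cohomology commutes with this union. So Proposition 4 applies, and $H^{D+1}(\Gamma;M)=0$.

Evaluation at $1\in\Gamma$ identifies $\operatorname{Hom}_\Gamma(X_j,M)$ with the homomorphisms $X_j\to W$ that send each $e$ into $W(\operatorname{sys}(e),r)$, for some $r$ independent of $e$. The quotient map $X_{D+1}\to W$ is a cocycle of this complex. It therefore equals $\bar s\partial$ for such a homomorphism $\bar s:X_D\to W$.

Lift $\bar s$ to $s:X_D\to X_{D+1}$, moving systoles a bounded distance. Then $\partial s\partial=\partial$ on $X_{D+1}$. Define
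$$\theta_j=\beta\alpha\quad(j<D),\qquad \theta_D=\beta(1-\partial s)\alpha,\qquad \theta_j=0\quad(j>D).$$
The identity $\partial s\partial=\partial$ makes $\theta$ a chain map. The support condition follows from those for $\alpha$, $\beta$ and $s$. ∎

Since $\mathcal{EL}$ is finite-dimensional, its covering dimension equals its integral cohomological dimension, by Alexandroff's theorem. The next lemma therefore gives $\dim\mathcal{EL}\le D-1$ and completes the proof of Theorem A.

**Lemma 6.** *$\check H^j(\mathcal{EL},A;\mathbb Z)=0$ for every closed $A\subset\mathcal{EL}$ and every $j\ge D$.*

*Proof.* Work in the metrizable space $\overline C=C^{(0)}\cup\mathcal{EL}$. The hull of a subset means the hull of its vertices.

For a family $\mathcal U$ of open subsets of $\overline C$ covering $\mathcal{EL}$, let $\Delta(\mathcal U)\subset\Delta_*$ be generated by the tuples lying in one member. Let $\mathcal U_A$ consist of the members meeting $A$. Then
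$$\check H^j(\mathcal{EL},A)=\varinjlim_{\mathcal U}H^j\bigl(\Delta(\mathcal U),\Delta(\mathcal U_A)\bigr).$$
If arbitrary points of $\overline C$ are allowed in tuples, this is tautness of Alexander–Spanier cohomology. Restricting to the dense set $C^{(0)}$ changes nothing, because both complexes have the homology of the nerve.

Represent a class by a cocycle $z$ on $\Delta(\mathcal U)$ vanishing on $\Delta(\mathcal U_A)$. Extend $z$ by zero to all tuples. Choose an open set $O\supset A$ with $\overline O\subset\bigcup\mathcal U_A$, and put $N=\operatorname{hull}_R(O\cup\{o\})$.

By (H), $\overline N\cap\mathcal{EL}\subset\overline O$. So we can refine $\mathcal U$ until each member either misses $N$ or lies in a member of the original $\mathcal U_A$. Setting $z=0$ on all tuples in $N$ then does not change $z$ on $\Delta(\mathcal U)$. Make this change.

Since $\theta_{j+1}=0$, the cochain $z\theta$ is a cocycle on all of $\Delta_*$. Hence $z\theta=\delta v$, where $v(\tau)=z\theta(o,\tau)$.

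By acyclic carriers, $1-\theta=\partial h+h\partial$ for a chain homotopy $h$ with $h(\tau)$ supported in $\operatorname{hull}_R(\tau)$. Both $v$ and $zh$ vanish on tuples in $O$.

By (H), there is a refinement $\mathcal V$ such that $\operatorname{hull}_R(V)$ lies in a member of $\mathcal U$ for each $V\in\mathcal V$, and every member of $\mathcal V_A$ lies in $O$. On $\Delta(\mathcal V)$ we have $z\partial h=0$, so
$$z=\delta(v+zh).$$
This primitive vanishes on $\Delta(\mathcal V_A)$, so the class is zero. ∎

## 7. Proof of Theorem B

One implication is clear, since $\dim\nu_n=n$. Assume throughout this section that $\dim\mathcal{EL}=n$.

We use the characterization of Nöbeling spaces due to Ageev, Levin and Nagórko [Na], in the form stated in [HP, §2]. An $n$-dimensional Polish space is homeomorphic to $\nu_n$ if it is $(n-1)$-connected, locally $(n-1)$-connected, and has the following *locally finite $n$-discs property*.

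> For every open cover $\mathcal U$ and every sequence of maps $f_i$ from $[0,1]^n$, there are maps $f_i'$, $\mathcal U$-close to $f_i$, whose images form a locally finite family.

By (G), only this property remains to be proved. We first construct suitable discs in $P$.

### Escaping families

For open $V\subset\mathcal{EL}$, put
$$\widetilde V=P\setminus\overline{\mathcal F\setminus\phi^{-1}(V)}.$$
This operation preserves finite intersections and the empty set, and $\widetilde V\cap\mathcal F=\phi^{-1}(V)$. Since $\mathcal F$ is dense and $\phi$ is closed, the sets $\widetilde V$ with $\lambda\in V$ form a neighbourhood basis of $\phi^{-1}(\lambda)$.

For an open cover $\mathcal U$ of $\mathcal{EL}$, call a subset of $P$ *$\mathcal U$-small* if it lies in $\widetilde U$ for some $U\in\mathcal U$. A countable family of compact subsets of $P$ *escapes* if each point of $\mathcal F$ has a neighbourhood meeting only finitely many members. We apply these terms to maps and singular chains through their images.

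Let $\Omega\subset P$ be the set where all Dehn–Thurston intersection coordinates are positive. Normalize their sum to be one. Then $\Omega$ is an open convex subset of $\mathbb R^{2n+1}$ containing $\mathcal F$. Every fibre of $\phi$ is convex in $\Omega$, because the coordinates are linear on standard train tracks [PH].

**Lemma 7.** *Let $0\le k<n$. For every open cover $\mathcal U$ of $\mathcal{EL}$ there is a cover $\mathcal V$ such that every escaping family of $\mathcal V$-small reduced $k$-cycles bounds an escaping family of $\mathcal U$-small chains.*

*Proof.* Let $\mathcal W$ star-refine $\mathcal U$. Choose $\mathcal V$ so that each $\widetilde V$ lies in $\Omega$ and has $\mathcal W$-small convex hull.

Given cycles $z_i$ as in the statement, write $z_i=\partial c_i$ with $c_i$ supported in $\widetilde W_i$ for some $W_i\in\mathcal W$. Choose $U_i\in\mathcal U$ containing the $\mathcal W$-star of $W_i$.

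Each fibre of $\phi$ has a convex $\mathcal W$-small neighbourhood meeting only finitely many $z_i$. Since $\dim\mathcal{EL}=n$, there is a countable open cover $\mathcal Y$ of multiplicity at most $n+1$ such that, for each $Y\in\mathcal Y$, the set $\widetilde{\operatorname{st}(Y)}$ lies in one of these neighbourhoods.

On $O=\bigcup\widetilde Y$, choose a partition of unity $(\psi_Y)$ subordinate to $(\widetilde Y)$. Choose points $x_Y\in\widetilde Y$ and set
$$\kappa(x)=\sum_Y\psi_Y(x)\,x_Y .$$

Let $L\subset O$ be compact, and put $L_i=L\setminus\widetilde U_i$. Let $\widehat L$ and $\widehat L_i$ be the unions of the segments $[x,\kappa(x)]$ over $x\in L$ and $x\in L_i$. By construction:

- $\kappa(L)$ lies in a finite union of simplices of dimension at most $n$;
- $\widehat L_i$ misses $c_i$, because each segment is $\mathcal W$-small;
- $\widehat L$ misses $z_i$ for all large $i$.

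For large $i$, the chain $c_i$ therefore defines a class in
$$H_{k+1}(P\setminus\widehat L_i,\;P\setminus\widehat L)\cong\check H^{2n-k}(\widehat L,\widehat L_i),$$
by Alexander duality. The inclusion $(L,L_i)\to(\widehat L,\widehat L_i)$ is homotopic to $\kappa$, which factors through a compact pair of dimension at most $n<2n-k$. So this class restricts to zero in
$$\check H^{2n-k}(L,L_i)\cong H_{k+1}(\widetilde U_i,\;\widetilde U_i\setminus L).$$

Thus $z_i$ bounds in $\widetilde U_i\setminus L$ for all large $i$. Exhaust the open set $O\supset\mathcal F$ by compact sets and diagonalize. ∎

To pass from homology to homotopy, consider the following statement.

> $(\mathrm{Fill}_k)$: For every open cover $\mathcal U$ there is a cover $\mathcal V$ such that every escaping family of $\mathcal V$-small maps $S^k\to P$ extends to an escaping family of $\mathcal U$-small maps of $(k+1)$-discs.

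**Lemma 8.** *If $n\ge2$, then $(\mathrm{Fill}_1)$ holds.*

*Proof.* Triangulate $T$ equivariantly by simplices of diameter at most one. The $\varepsilon$-thin part is simply connected and $T$ is contractible. So there is an equivariant homotopy of $T^{(2)}$ into the thin part, stationary on the simplices already there. Only finitely many orbits of simplices move.

Continue this homotopy by the pinching flow, obtaining
$$\Psi:T^{(2)}\times[0,\infty)\to T.$$
It changes $\operatorname{sys}$ by a bounded amount. It is proper, because the first stage moves points a bounded distance and the second is a flow along which the shortest length decays exponentially.

Given a loop $\omega$ in $P$ and $t>0$, cone $\omega\times\{t\}\subset T$ to one of its points along Teichmüller geodesics. Push this disc into $T^{(2)}$, moving points only within simplices, and apply $\Psi_t$. Add the annulus swept out by the boundary. The resulting disc $B(\omega,t)$ has boundary $\omega\times\{t\}$ and satisfies:

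(a) its distance from $x_0$ tends to infinity with $t$, uniformly in $\omega$;

(b) the systole of each of its points lies uniformly close to a geodesic joining two systoles of points of $\omega\times\{t\}$.

For large $t$, project $B(\omega,t)$ radially to $P$.

Let $\lambda\in U\in\mathcal U$. There are a neighbourhood $V$ of $\lambda$ and a number $t_V$ such that the projected disc lies in $\widetilde U$ whenever $\omega\subset\widetilde V$ and $t\ge t_V$. Indeed, as $V$ shrinks to $\lambda$ and $t\to\infty$, the boundary systoles tend to $\lambda$ by (K). So do all systoles on the disc, by (b) and (H). Now apply (K) again. These sets $V$ form the cover $\mathcal V$.

For an escaping family $\omega_i\subset\widetilde V_i$, take $t_i\ge\max(i,t_{V_i})$. Suppose the projected discs accumulate at $\mu\in\mathcal F$. By (a) and (K), systoles of points of the discs $B(\omega_i,t_i)$ accumulate at $\phi(\mu)$. By (b) and (H), so do systoles of boundary points. By (K), the loops $\omega_i$ then accumulate on $\mathcal F$, a contradiction. ∎

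**Lemma 9.** *$(\mathrm{Fill}_k)$ holds for every $0\le k<n$.*

*Proof.* The cases $k=0$ and $k=1$ follow from Lemmas 7 and 8. For $k\ge2$ we use induction and the eventual Hurewicz argument (compare [Fe]).

By Lemma 7, a sufficiently small escaping family of $k$-spheres extends to a small escaping family of maps of finite complexes $Z_i\supset S^k$, with $S^k$ null-homologous in $Z_i$.

Apply $(\mathrm{Fill}_0),\dots,(\mathrm{Fill}_{k-1})$ successively to extend these maps over
$$Z_i'=Z_i\cup\operatorname{Cone}\bigl(Z_i^{(k-1)}\bigr),$$
sending the cone point into the image of $Z_i$. Each $Z_i'$ has finitely many cells, so the families escape at every stage. Choosing the finitely many covers backwards by star-refinement keeps the final maps $\mathcal U$-small.

The complex $Z_i'$ is $(k-1)$-connected. By the Hurewicz theorem, $S^k$ is null-homotopic in it. This gives the required discs. ∎

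### Returning to $\mathcal{EL}$

Call $\mu\in P$ and $\lambda\in\mathcal{EL}$ *$\eta$-close* if the support of $\mu$ and some diagonal extension of $\lambda$ have tangent lines within distance $\eta$ in the projective tangent bundle of $S$. We need only the following weak form of Gabai's approximation theorem [Ga, §13].

> For a generic PL map $h:[0,1]^n\to P$ and $\eta>0$, there is a continuous $f':[0,1]^n\to\mathcal{EL}$ such that each $f'(t)$ is $\eta$-close to $h(s)$ for some $s$ with $|s-t|<\eta$.

Suppose $\mu_j$ and $\lambda_j$ are $\eta_j$-close, with $\eta_j\to0$. Then
$$\lambda_j\to\lambda\iff\text{every accumulation point of }(\mu_j)\text{ lies in }\phi^{-1}(\lambda).\tag{3}$$

To see this, pass to subsequences along which the supports and the diagonal extensions have Hausdorff limits. These two limits share a leaf. A lamination containing $\lambda$ is a diagonal extension of $\lambda$, and the closure of each of its leaves contains $\lambda$. So one limit contains $\lambda$ exactly when the other does, which is (3).

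Now let $\mathcal U$ and $f_i:[0,1]^n\to\mathcal{EL}$ be given. By (3), there is an open cover $\mathcal W$ with the following property. For each $W\in\mathcal W$ there are $U_W\in\mathcal U$ containing $W$ and $\eta_W>0$, such that every ending lamination $\eta_W$-close to a point of $\widetilde W$ lies in $U_W$.

We construct an escaping family $h_i:[0,1]^n\to P$ and triangulations of the cubes such that, for each simplex $\tau$ of the $i$-th cube,
$$f_i(\tau)\subset W\quad\text{and}\quad h_i(\tau)\subset\widetilde W\qquad\text{for some }W\in\mathcal W.\tag{4}$$

Starting from $\mathcal W$, choose covers backwards using star-refinement and $(\mathrm{Fill}_{n-1}),\dots,(\mathrm{Fill}_0)$. End with a locally finite cover $\mathcal V$. Triangulate the $i$-th cube so finely that $f_i$ maps each simplex into a member of $\mathcal V$.

For each $V\in\mathcal V$, fix a simple closed curve $\alpha_V\in\widetilde V$. By local finiteness, the closure of this set of curves misses $\mathcal F$. Send each vertex $v$ of the $i$-th cube to some $\alpha_V$ with $f_i(v)\in V$. The vertex images escape. Extend over successive skeleta by Lemma 9, simultaneously for all $i$. This gives an escaping family satisfying (4).

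Perturb $h_i$ by less than $1/i$ to a generic PL map, retaining (4). Choose $\eta_i<1/i$ so small that, for each simplex $\tau$ and its chosen $W$, we have $\eta_i<\eta_W$ and $h_i$ maps the $\eta_i$-neighbourhood of $\tau$ into $\widetilde W$. Let $f_i'$ be Gabai's $\eta_i$-approximation to $h_i$.

Both $f_i(\tau)$ and $f_i'(\tau)$ lie in $U_W$, so $f_i'$ is $\mathcal U$-close to $f_i$. If the images of the $f_i'$ were not locally finite at some $\lambda$, then (3) would make the $h_i$ accumulate on $\phi^{-1}(\lambda)$. This is impossible because the $h_i$ escape.

So $\mathcal{EL}$ has the locally finite $n$-discs property, and $\mathcal{EL}\cong\nu_n$. For $g\le3$, Theorem A supplies the hypothesis $\dim\mathcal{EL}=n$. This proves Theorem B. ∎
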